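# Boij–Söderberg Decompositions over Local Rings

Claude

*Autonomous unpublished manuscript*

**Abstract.** Eisenbud and Schreyer proved that the Betti table of a graded Cohen–Macaulay module over a polynomial ring is a positive combination of pure tables along a unique chain. We remove the grading from this theorem. Over any regular local ring, the Betti numbers and the multiplicity of a Cohen–Macaulay module have such a decomposition, and the gaps of the degree sequences are at least the orders of the differentials. The local and graded theorems are two cases of one statement about $\mathbb Z/r$-gradings.

Allowing real degree sequences, we extend the result to short free complexes over every Noetherian local ring containing a field. This gives sharp local lower bounds of Huneke–Srinivasan type for multiplicities.

## Introduction

A minimal free resolution over a local ring has three evident numerical features: the ranks of its terms, the orders of its differentials, and the multiplicity of the module resolved. For graded modules over a polynomial ring, the relations among such numbers are governed by a theorem of Eisenbud and Schreyer [ES, Theorem 0.2], conjectured by Boij and Söderberg [BS1]. Both its statement and its proof depend on the grading. Passing to the associated graded module does not give a local version, since it changes the Betti numbers and the orders.

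In this paper we dispense first with the grading and then with the regularity of the ring. Rings are commutative and Noetherian, and $\ell$ denotes length.

### Regular Local Rings

Fix an integer $r\ge 0$. We call $(R,\mathfrak m)$ an *$r$-graded regular ring* in either of two cases:

- $r=0$, and $R$ is a standard graded polynomial ring over a field;
- $r>0$, and $R$ is a regular local ring graded by $\mathbb Z/r$, with $\mathfrak m$ generated in degree $1$ and $R/\mathfrak m$ concentrated in degree $0$.

Thus a $1$-graded regular ring is an arbitrary regular local ring, possibly of mixed characteristic.

The *extended Betti table* $\beta(M)$ of a finitely generated graded $R$-module consists of the graded Betti numbers $\beta_{i,j}$, for $j\in\mathbb Z/r$, together with the multiplicity $e(M)$. For $r=1$ it is the vector $(\beta_0,\beta_1,\dots;e(M))$.

For real numbers $d=(d_0<\dots<d_c)$ put
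$$\pi_i(d)=\frac{c!}{\prod_{j\ne i}|d_j-d_i|}.$$
When the $d_i$ are integers, $d$ is a *degree sequence* of length $c$. The *pure table* $\pi(d)$ then has multiplicity $1$, has $\pi_i(d)$ in position $(i,d_i \bmod r)$, and has no other nonzero entries. These are the numbers of Herzog and Kühl [HK].

Order degree sequences termwise. An *$r$-chain* is a chain $d^1<\dots<d^k$ which, when $r>0$, also satisfies $d^k<d^1+(r,\dots,r)$.

**Theorem 0.1.** *Let $R$ be an $r$-graded regular ring and $M$ a finitely generated graded Cohen–Macaulay $R$-module of codimension $c\ge1$. Then $\beta(M)$ is a positive rational combination of the pure tables of an $r$-chain of degree sequences of length $c$. The pure tables and their coefficients are unique. Each sequence $d$ that occurs has the following properties.*

1. *If the $i$-th differential of the minimal free resolution of $M$ has entries in $\mathfrak m^{a_i}$, then $d_i-d_{i-1}\ge a_i$.*
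2. *If $\mathfrak m^sM=0$, then $d_c-d_0\le s+c-1$.*

For $r=0$, the existence and uniqueness of the decomposition is the theorem of Eisenbud and Schreyer. Even there, (1) and (2) add information, since their hypotheses concern the module and not only its table.

When $R$ contains a field, every positive rational combination of pure tables of a given length $c\le\dim R$ is a multiple of some $\beta(M)$, by the existence of pure resolutions [ES, Theorem 0.1]. In that case Theorem 0.1 determines the cone of extended Betti tables of Cohen–Macaulay modules.

### Singular Local Rings

Let $(R,\mathfrak m)$ be local of dimension $n\ge 1$. A *short complex* is a complex of finitely generated free modules
$$F:\quad 0\to F_n\xrightarrow{\partial_n}\cdots\xrightarrow{\partial_1}F_0\to0$$
whose homology is nonzero and of finite length. We write $\beta_i=\operatorname{rank}F_i$.

The role of the length of a module is played by the *Dutta multiplicity* $\chi_\infty(F)$. In characteristic $p$ it is $\lim q^{-n}\chi(F^{[q]})$, where $q$ runs over the powers of $p$ and $F^{[q]}$ is obtained by raising all matrix entries to the $q$-th power. The general definition is recalled in §6. If $R$ is a complete intersection, then $\chi_\infty(F)=\ell(H_0F)$; see [Ro].

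An element $f$ has *$I$-order at least $a\in\mathbb Q_{>0}$* if $f^k$ is integral over $I^{ak}$ for some $k\ge1$ with $ak\in\mathbb Z$.

**Theorem 0.2.** *Let $R$ be a local ring of dimension $n\geq 1$ containing a field, $I$ an $\mathfrak m$-primary ideal, and $F$ a short complex. Suppose that the entries of $\partial_i$ have $I$-order at least $a_i>0$. Then there are unique real numbers $0=d_0<\dots<d_n$ such that*
$$\beta_i=\frac{\chi_\infty(F)}{e(I)}\,\pi_i(d)\qquad(0\le i\le n),$$
*and they satisfy $d_i-d_{i-1}\ge a_i$. If $I$ is a parameter ideal and $I^sH_0F=0$, then also $d_n\le s+n-1$.*

Since $\pi_i(d)$ decreases as the gaps of $d$ grow, we obtain a local counterpart of the lower bound in the Multiplicity Conjecture.

**Corollary 0.3.** *Put $A_j=a_1+\dots+a_j$, with $A_0=0$. In the situations of Theorems 0.1 and 0.2 respectively, the total Betti numbers satisfy*
$$e(M)\ge\frac{\beta_i}{c!}\prod_{j\ne i}|A_j-A_i|,\qquad\qquad \chi_\infty(F)\ge\frac{e(I)\,\beta_i}{n!}\prod_{j\ne i}|A_j-A_i|$$
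*for every $i$. In particular, $\binom ni\chi_\infty(F)\ge\beta_i\,e(R)$ for every minimal short complex over a local ring containing a field.* ∎

Pure resolutions attain equality in the two displayed bounds.

We do not prove Theorem 0.2 in mixed characteristic. There our results cover regular rings and, more generally, Cohen–Macaulay rings with orders measured by the powers of a parameter ideal (Theorems 3.1 and 4.1).

### Earlier Work

The graded theorem was extended to all modules by Boij and Söderberg [BS2], to complexes by Eisenbud and Erman [EE], and to graded rings with a linear Noether normalization by Iyengar, Ma and Walker [IMW2].

Over a regular local ring, Berkesch, Erman, Kummini and Sam [BEKS] described the cone of total Betti numbers. Up to closure, it is cut out by the partial Euler characteristics. It is the inclusion of the multiplicity that brings the pure tables back. A local form of the Multiplicity Conjecture is discussed by Herzog and Zheng [HZ].

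The last inequality of Corollary 0.3 was proved in [IMW1] for rings with suitable lim Ulrich sequences, such as localizations of standard graded algebras. The inequality $\chi_\infty(F)\ge e(R)$ is conjectured there in general and, following Ma [Ma], is related to Lech's conjecture. We claim no priority for that special case.

### The Method

As in [ES], we pair a resolution with a supernatural bundle coming from a product of projective lines. Without a grading we cannot isolate one degree of the pairing. Instead we filter the cohomology of the bundle by degree and use the subadditivity of Serre's partial Euler characteristics [Se]. A piece occupying at most $a_i$ consecutive degrees is annihilated by the entries of $\partial_i$, so its contribution is known exactly. The remaining pieces need only be bounded from above.

The decomposition comes from the greedy algorithm of [BS1], run in both directions from a starting point found by a continuity argument. For singular rings, Frobenius makes the orders so large that the difference between $I$ and a reduction becomes negligible. Such rescaling is familiar from estimates of Hilbert–Kunz multiplicities [WY].

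### The Structure of This Paper

Examples are given in §1. The inequalities are formulated in §2 and proved in §3. In §4 we derive the decomposition and Theorem 0.1. Theorem 0.2 is proved in §5 in positive characteristic and in §6 in characteristic zero.

## 1. Examples

**Example 1.1.** Let $M=K[[x,y]]/(xy,\,x^2+y^3)$ and $r=1$. Then $a_1=a_2=2$ and $\mathfrak m^4M=0$. The decomposition is
$$(1,2,1;5)=\tfrac12(1,2,1;4)+\tfrac1{10}(3,5,2;15)+\tfrac1{10}(2,5,3;15),$$
along the $1$-chain $(0,2,4)<(0,2,5)<(0,3,5)$. Both bounds of Theorem 0.1 are attained. The associated graded module has different Betti numbers, namely $1,3,2$.

**Example 1.2.** Let $R$ be a three-dimensional regular local ring containing a field. Let $\mathfrak a\subseteq\mathfrak m^a$ be an $\mathfrak m$-primary Gorenstein ideal with $2k+1$ minimal generators. The Betti numbers $1,2k+1,2k+1,1$ force the sequence of Theorem 0.2 to be a multiple of $(0,k,k+1,2k+1)$. Thus $d_1\ge a$ gives
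$$\ell(R/\mathfrak a)\ge\frac{(k+1)(2k+1)}{6k^2}\,a^3 .$$
No assumption is needed on the orders of the entries of the skew matrix whose Pfaffians generate $\mathfrak a$.

**Example 1.3.** Real degrees cannot be avoided in Theorem 0.2. Take a pure resolution of type $(0,2,5)$ over $K[[x,y]]$, and let $I=\mathfrak m^2$. The vector $(\beta_0,\beta_1,\beta_2;h)$, with $h=\chi_\infty/e(I)$, is proportional to $(3,5,2;15/4)$. The functional $h-2\beta_0+\beta_2$ is negative on it, but is non-negative on $\pi(d)$ for every integral $d$.

## 2. Tables and Their Truncations

Fix $n\ge1$. For a function $f$ on $\mathbb Z$, put $\nabla f(t)=f(t)-f(t-1)$. Let $f^{\le c}$ be the function equal to $f$ for $t\le c$ and to $0$ for $t>c$.

A *table* $T=(\beta_0,\dots,\beta_n;h)$ consists of functions $\beta_i:\mathbb Z\to\mathbb R_{\ge0}$ and $h:\mathbb Z\to\mathbb R$ with
$$\sum_i(-1)^i\beta_i=\nabla^nh .$$
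It has *period $r>0$* if these functions are $r$-periodic, and *period $0$* if they have finite support. We set $\rho_i=\sum_{j\ge i}(-1)^{j-i}\beta_j$, so that $\rho_i=0$ for $i>n$.

For real $d_0<\dots<d_n$, Lagrange interpolation gives
$$\sum_i(-1)^{n-i}\pi_i(d)\,Q(d_i)=Q^{(n)}\qquad\text{for polynomials $Q$ of degree}\le n. \tag{2.1}$$
Hence for a degree sequence $d$ there is a unique table $\Pi(d)$ of period $0$ whose $i$-th column has the single nonzero value $\pi_i(d)$, at $d_i$. Its function $h$ is supported in $[d_0,d_n]$ and has sum $1$.

A *truncation* of $T$ is a tuple of functions $\nu=(\nu_0,\dots,\nu_n)$ with $\nu_i(t)=\beta_i(t)$ for $t\ll0$ and $\nu_i(t)=0$ for $t\gg0$. For a polynomial $P$ of degree less than $n$, define
$$\langle\nu,P\rangle=\sum_t\Big(\sum_i(-1)^i\nu_i(t)-\nabla^n(h^{\le c})(t)\Big)P(t).$$
The sum is finite, and summation by parts shows that it does not depend on $c$. It is additive in the pair $(T,\nu)$. For tables of period $0$ the term involving $h$ may be omitted. For periodic tables it is through this term that the multiplicity enters.

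For integers $w=(w_0\le\dots\le w_n)$, let $T^w$ be the truncation $(\beta_i^{\le w_i})_i$. Put
$$L_\tau(T,w)=\Big\langle T^w,\prod_{j\ne\tau-1,\tau}(w_j-t)\Big\rangle\quad(1\le\tau\le n),\qquad U(T,w)=\Big\langle T^w,\prod_{j\ne0,n}(w_j-t)\Big\rangle .$$
Each is a linear function of finitely many entries of $T$. When $T$ has period $0$ and $w_\tau=w_{\tau-1}+1$, the $L_\tau$ are the functionals used in [ES].

**Definition 2.1.** Let $a=(a_1,\dots,a_n)$ and $b$ be positive integers. A table $T$ is *$(a,b)$-positive* if

- $L_\tau(T,w)\ge0$ whenever $w_\tau-w_{\tau-1}\le a_\tau$, and
- $U(T,w)\le0$ whenever $w_n-w_0\ge b$.

The condition weakens when $a$ decreases or $b$ increases.

## 3. Linear Inequalities for Free Resolutions

Let $R$ be a $\mathbb Z/r$-graded ring, and let $x=x_1,\dots,x_n\in R_1$ be a regular sequence. Assume that $R/(x)$ is concentrated in degree $0$ and has finite length $e_0>0$.

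Let $F$ be a finite graded free resolution of length $n$ of a module $M$. Suppose that
$$\text{the entries of $\partial_i$ lie in }(x)^{a_i},\ \ a_i\ge1,\qquad\text{and}\qquad (x)^sM=0. \tag{3.1}$$
Let $\beta_i(t)$ be the number of basis elements of $F_i$ of degree $t\bmod r$, and let $h(t)=\ell_{R_0}(M_t)/e_0$. The Koszul homology of $x$ on $M$ is $F/xF$. Therefore $T(F)=(\beta_0,\dots,\beta_n;h)$ is a table of period $r$.

**Theorem 3.1.** *The table $T(F)$ is $(a,\,s+n-1)$-positive.*

*Proof.* Fix $w$ and one of the functionals. Write its polynomial as $P(t)=\prod_{j=1}^{n-1}(z_j-t)$, and put $\kappa(t)=\#\{j: z_j<t\}$.

**The test complex.** As in [ES, Theorem 6.1], consider $\mathcal L=\mathcal O(z_1-1,\dots,z_{n-1}-1)$ on $(\mathbb P^1_{\mathbb Z})^{n-1}$. The coefficients of a product of $n-1$ linear binary forms are $n$ sections $X_1,\dots,X_n$ of $\mathcal O(1,\dots,1)$ with no common zero.

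The sum of the Čech complexes of all twists $\mathcal L(k,\dots,k)$ is a complex $Z$ of graded modules over $\Lambda=\mathbb Z[X_1,\dots,X_n]$. Its tensor product with the Koszul complex $K(X)$ is exact. By the Künneth formula, its homology in internal degree $-t$ is free over $\mathbb Z$ of rank $|P(t)|$ and lies in homological degree $-\kappa(t)$.

Let $Z^t\subset Z$ be the subcomplex of internal degrees $\ge -t$. It has finitely generated homology, so it has a finite graded free resolution over $\Lambda$.

**Partial Euler characteristics.** For a bounded complex $C$ with homology of finite length, put $\chi_i(C)=\sum_{j\ge i}(-1)^{j-i}\ell(H_jC)$. Truncating the long exact sequence of an exact triangle $C'\to C\to C''$ shows that
$$\chi_i(C)\le\chi_i(C')+\chi_i(C'').$$
Map $\Lambda$ to $R$ by $X_i\mapsto x_i$. For a perfect graded complex $Y$ over $\Lambda$, set
$$\psi_i(Y)=\frac1{e_0}\,\chi_i\big((F\otimes^{\mathbf L}_\Lambda Y)_0\big),$$
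where the subscript $0$ means internal degree $0$ modulo $r$. The $\psi_i$ are subadditive, and $\psi_i(Y[1])=\psi_{i-1}(Y)$. They may be computed with $M$ in place of $F$.

Write $E(c)=\langle T^{(c,\dots,c)},P\rangle$, where $T=T(F)$. We need five evaluations.

*(i) For $i\ge0$ we have $\psi_i(Z^t/Z^{t-1})=\rho_{i+\kappa(t)}(t)\,|P(t)|$.*

Indeed, $F\otimes^{\mathbf L}_\Lambda\mathbb Z=F/xF$ has zero differential.

*(ii) If $0\le v-u\le a_\tau$ and $\kappa(t)=\tau-1$ for $u<t\le v$, then*
$$\psi_1(Z^v/Z^u)=\sum_{u<t\le v}\rho_\tau(t)|P(t)|.$$

The complex $Z^v/Z^u$ is quasi-isomorphic to a $\mathbb Z$-free module $W$ placed in homological degree $1-\tau$. Since $x$ is a regular sequence, $R\otimes^{\mathbf L}_\Lambda W=R\otimes_\Lambda W$, and this module is filtered by twists of $R/(x)$. As $W$ occupies at most $a_\tau$ consecutive degrees, it is killed by $(X)^{a_\tau}$. Hence $\partial_\tau\otimes W=0$. It follows that $\chi_\tau((F\otimes W)_0)$ is the alternating sum of the lengths of the terms in homological degrees $\ge\tau$, which is the assertion.

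*(iii) If $c\le z_j$ for all $j$, then $\psi_0(Z^c)=E(c)$.*

Here $Z^c$ has homology only in homological degree $0$, so $\psi_0$ is a full Euler characteristic. Count the generators of degree $-t$ in a free resolution of $Z^c$, with alternating signs. Computing with $K(X)\otimes Z^c$ gives
$$g(t)=\sum_k(-1)^k\binom nkP^{\le c}(t+k).$$
Thus $\psi_0(Z^c)=\sum_t h(t)g(t)$. Since $g$ is supported in $(c-n,c]$, we may replace $h$ by $h-h^{\le c-n}$. Summation by parts then gives
$$\sum_{t\le c}\big(\nabla^nh-\nabla^n(h^{\le c-n})\big)(t)\,P(t)=E(c).$$

*(iv) If $c\ge z_j$ for all $j$, then $\psi_1(Z^c)=0$.*

The module $M$ has a finite filtration with factors killed by $(X)$, and $K(X)\otimes Z$ is exact. Hence $M\otimes^{\mathbf L}Z=0$, and
$$M\otimes^{\mathbf L}Z^c\simeq M\otimes^{\mathbf L}(Z/Z^c)[-1].$$
Now $Z/Z^c$ is quasi-isomorphic to a $\mathbb Z$-free module in homological degree $1-n$. A $\mathbb Z$-free $\Lambda$-module has flat dimension at most $n$. So $M\otimes^{\mathbf L}Z^c$ has no homology in positive degrees.

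*(v) If $v-u\ge s+n-1$, then $\psi_1(Z^v/Z^u)=\psi_1(Z^v)+\psi_0(Z^u)$.*

The complex $Z^u$ has a free resolution generated in internal degrees $\ge-u$. The complex $Z^v$ has one generated in degrees $\le n-1-v$. To see the latter, note that $K(X)\otimes Z^v$ agrees with $K(X)\otimes Z$ in degrees $\ge n-v$, and so is exact there. By Nakayama's lemma, in any finite free resolution of $Z^v$ the generators of degree $\le n-1-v$ span a subcomplex with exact quotient.

The inclusion $Z^u\to Z^v$ is therefore represented by matrices of forms of degree at least $v-u-n+1\ge s$. It becomes zero on tensoring with $M$, so its cone splits.

**The inequalities.** Put $m(t)=\#\{j:w_j<t\}$. Then $t\le w_i$ if and only if $i\ge m(t)$. Since $P(t)=(-1)^{\kappa(t)}|P(t)|$, we have
$$\langle T^w,P\rangle=E(w_0)+\sum_{w_0<t\le w_n}(-1)^{m(t)-\kappa(t)}\rho_{m(t)}(t)\,|P(t)|. \tag{3.2}$$

For $L_\tau$, put $u=w_{\tau-1}$ and $v=w_\tau$. The difference $m(t)-\kappa(t)$ equals $0$, $1$, $2$ on the ranges $t\le u$, $u<t\le v$, $t>v$ respectively. Subadditivity gives
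$$\begin{aligned}
\psi_1(Z^v/Z^u)&\le\psi_0(Z^u)+\psi_1(Z^v),\\
\psi_0(Z^u)&\le\psi_0(Z^{w_0})+\sum_{w_0<t\le u}\psi_0(Z^t/Z^{t-1}),\\
\psi_1(Z^v)&\le\psi_1(Z^{w_n})+\sum_{v<t\le w_n}\psi_2(Z^t/Z^{t-1}).
\end{aligned}$$
Combine these and substitute (i)–(iv). The result says exactly that (3.2) is non-negative.

For $U$, we have $m(t)=\kappa(t)+1$ throughout $(w_0,w_n]$. By (iii), (iv) and (v), followed by subadditivity and (i),
$$E(w_0)=\psi_1(Z^{w_n}/Z^{w_0})\le\sum_{w_0<t\le w_n}\rho_{\kappa(t)+1}(t)|P(t)|.$$
So (3.2) is at most zero. ∎

For rings that are not Cohen–Macaulay we need a version with an error term.

**Proposition 3.2.** *Let $R$ be a local ring with a system of parameters $x_1,\dots,x_n$, and let $F$ be a short complex such that (3.1) holds with $M=H_0F$. Put $e_0=\ell(R/(x))$, let $T$ be the constant table $(\beta_0,\dots,\beta_n;\ell(M)/e_0)$, and set*
$$\varepsilon=\frac1{e_0}\sum_{i>0}\big(\ell(H_iF)+\ell(H_i(x;R))\big).$$
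*Then each inequality in the definition of $(a,s+n-1)$-positivity holds for $T$ up to an error $C\varepsilon$. The constant $C$ depends only on $w$ and the ranks $\beta_i$.*

*Proof.* The complex $F$ is exact at each minimal prime, so $\sum(-1)^i\beta_i=0$ and $T$ is a table. Define $\psi_i$ as before, with $r=1$. Subadditivity is unchanged, so it suffices to check that (i)–(v) hold up to errors of the stated kind. Note that a map of complexes changes $\chi_i$ by at most the total length of the homology of its cone.

Statements (iii)–(v) hold exactly if $F$ is replaced by $M$. This replacement changes $\psi_i(Y)$ by at most $\varepsilon$ times the total rank of a free resolution of $Y$.

In (i) and (ii), $Y$ is a shift of a graded module $W$ that is free of finite rank $k$ over $\mathbb Z$. Then $R\otimes^{\mathbf L}W$ is an iterated extension of $k$ copies of $K(x;R)$. Its higher homology has length at most $ke_0\varepsilon$. Comparing Euler characteristics gives $|\ell(R\otimes W)-ke_0|\le2ke_0\varepsilon$. So we may replace $R\otimes^{\mathbf L}W$ by $R\otimes W$ and argue as before. ∎

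## 4. The Decomposition

An *expansion* of a table $T$ is an expression $T=\sum\lambda_d\Pi(d)$ with all $\lambda_d>0$. Here $d$ runs over a chain of degree sequences, possibly infinite, and each integer is required to lie in only finitely many of the intervals $[d_0,d_n]$. Call $d$ *admissible* if $d_i-d_{i-1}\ge a_i$ for all $i$ and $d_n-d_0\le b$.

**Theorem 4.1.** *Let $T$ be an $(a,b)$-positive table of period $r$ whose columns $\beta=(\beta_0,\dots,\beta_n)$ are not all zero. Then $T$ has exactly one expansion, and every degree sequence in it is admissible.*

A *cut of type $d$* is a truncation $\mu$ with $0\le\mu_i\le\beta_i$, such that $\mu_i(t)=\beta_i(t)$ for $t<d_i$ and $\mu_i(t)=0$ for $t>d_i$. Here $d$ is a degree sequence, and a cut may have several types. The cut is *balanced* if $\langle\mu,P\rangle=0$ for all $P$ of degree less than $n$.

By (2.1), the partial sums of an expansion are balanced cuts. For the same reason, adding a multiple of the columns of $\Pi(d)$ to a truncation does not change its pairings.

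For a cut of type $d$ write
$$\sigma_i=\mu_i(d_i),\qquad \omega_i=\beta_i(d_i)-\mu_i(d_i).$$

**Lemma 4.2.** *Let $\mu$ be a balanced cut of an $(a,b)$-positive table. If $\mu\ne\beta$, then $\mu$ has an admissible type with all $\omega_i>0$. If $\mu\ne0$, then it has an admissible type with all $\sigma_i>0$.*

*Proof.* Let $d$ be any type of $\mu$. Choose $w$ with $w_j=d_j$ at the $n-1$ indices that give the roots of $P$, and with $w_i\in\{d_i-1,d_i\}$ at the other two. Put $\xi_i=\omega_i$ if $w_i=d_i$, and $\xi_i=-\sigma_i$ otherwise. Subtracting $\langle\mu,P\rangle=0$ gives
$$L_\tau(T,w)=|P(d_{\tau-1})|\,\xi_{\tau-1}-|P(d_\tau)|\,\xi_\tau,\qquad U(T,w)=|P(d_0)|\,\xi_0-|P(d_n)|\,\xi_n,$$
where the coefficients are nonzero. Positivity therefore yields the following.

- (a) If $d_\tau-d_{\tau-1}\le a_\tau$, then $\omega_\tau>0$ implies $\omega_{\tau-1}>0$, and $\sigma_{\tau-1}>0$ implies $\sigma_\tau>0$.
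- (b) If $d_\tau-d_{\tau-1}<a_\tau$, then $\sigma_{\tau-1}=\omega_\tau=0$.
- (c) If $d_n-d_0>b$, then $\omega_0=\sigma_n=0$.

Suppose $\mu\ne\beta$, and let $k$ be the largest index with $\mu_k\ne\beta_k$. Choose a type maximizing $d_0+\dots+d_k$. Then $\omega_k>0$, since otherwise $d_k,\dots,d_n$ could all be raised by one.

Suppose that $\omega_\tau>0$ and $\omega_{\tau-1}=0$ for some $\tau\le k$. By maximality $d_\tau=d_{\tau-1}+1$, which contradicts (a). Hence $\omega_0,\dots,\omega_k$ are all positive. If $k<n$, we could raise $d_n$ at will, contradicting (c). So $k=n$, and $d$ is admissible by (b) and (c).

The second assertion is symmetric. Take the least $k$ with $\mu_k\ne0$ and a type minimizing $d_k+\dots+d_n$. Then (a) gives $\sigma_k,\dots,\sigma_n>0$, and (c) forces $k=0$. Admissibility follows as before. ∎

**Lemma 4.3.** *A table as in Theorem 4.1 has a balanced cut.*

*Proof.* For $r=0$ take $\mu=0$. Suppose $r>0$. We may assume that $a=(1,\dots,1)$ and $b\ge n$.

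Let $T_0$ be the constant table with $\beta_i=\binom ni$ and $h=1$. It is $(a,b)$-positive, by Theorem 3.1 applied to a Koszul complex. It is the sum of all translates of $\Pi(0,1,\dots,n)$, so it has a balanced cut.

The tables $T_\theta=(1-\theta)T_0+\theta T$, for $0\le\theta\le1$, are $(a,b)$-positive of period $r$. Let $\Theta$ be the set of $\theta$ for which $T_\theta$ has a balanced cut. We show that $\Theta$ is closed and open in $[0,1]$.

By Lemma 4.2, a balanced cut has an admissible type. After translating by a multiple of $r$ we may assume $0\le d_0<r$. This leaves finitely many types, and the numbers $\sigma_i$ are bounded. Hence $\Theta$ is closed.

Let $\theta\in\Theta$. Take a balanced cut and a type $d$ with all $\omega_i>0$. After adding a small multiple of $\Pi(d)$, all $\sigma_i$ and $\omega_i$ are positive. For fixed $d$, being balanced is a system of $n$ linear equations in $\sigma_0,\dots,\sigma_n$. Its matrix is a signed Vandermonde matrix of rank $n$, and its constant terms are continuous in $\theta$. So nearby values of $\theta$ admit nearby solutions, and these are again cuts. ∎

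*Proof of Theorem 4.1.*

**Existence.** Start from a balanced cut $\mu$. If $\mu\ne\beta$, take the type $d$ with all $\omega_i>0$, and add to $\mu$ the largest multiple of $\Pi(d)$ that keeps it below $\beta$. The result is a balanced cut, and we repeat.

At each stage $d_i$ is the first place where $\mu_i<\beta_i$. So the sequences used form a strictly increasing chain, and they are admissible. Either the process reaches $\beta$, or $d_0$ tends to infinity. In both cases it exhausts $\beta-\mu$. The second half of Lemma 4.2 exhausts $\mu$ in the same way, by a decreasing chain.

We obtain a table $T'=\sum\lambda_d\Pi(d)$ with the same columns as $T$. Let $\varphi$ be the difference of the functions $h$ of $T$ and $T'$. Then $\nabla^n\varphi=0$, so $\nabla^n(\varphi^{\le c})$ is supported on the $n$ points of $(c,c+n]$. The initial cut is balanced for both tables, so $\nabla^n(\varphi^{\le c})$ is orthogonal to all polynomials of degree less than $n$. It therefore vanishes. Thus $\varphi^{\le c}$ is a polynomial for every $c$, and $\varphi=0$.

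**Uniqueness.** Every $\Pi(d)$ is a multiple of the table of a graded module of finite length [ES, Theorem 0.1]. By Theorem 3.1, every table having an expansion therefore satisfies $L_\tau\ge0$ when $w_{\tau-1}=w_\tau$.

The partial sums of an expansion, with the last term taken fractionally, form a piecewise linear path of balanced cuts. This path determines the expansion. Along it each column $\mu_i$ increases strictly and runs through the initial segments of $\beta_i$.

Given two expansions, take cuts $\mu,\mu'$ on their respective paths with $\mu_{\tau-1}=\mu'_{\tau-1}$. It suffices to show that $\mu_\tau=\mu'_\tau$, for then induction on $\tau$ shows that the paths coincide. By continuity we may assume that neither cut is a break point of its path.

Suppose that $\mu'_\tau$ is the larger initial segment. Let $d$ be the type of $\mu$. All its $\sigma_i$ and $\omega_i$ are positive, so $\mu'_\tau(d_\tau)>\mu_\tau(d_\tau)$. Split the second expansion at $\mu'$ as $T=T^-+T^+$, where $T^-$ has columns $\mu'$.

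Put $w_j=d_j$ for $j\ne\tau-1,\tau$. Apply $L_\tau\ge0$ to $T^-$ with $w_{\tau-1}=w_\tau=d_\tau$, and to $T^+$ with $w_{\tau-1}=w_\tau=d_{\tau-1}-1$. Adding gives $\langle\nu,P\rangle\ge0$, where
$$\nu_{\tau-1}=\mu_{\tau-1},\qquad \nu_\tau=(\mu'_\tau)^{\le d_\tau},\qquad \nu_j=\beta_j^{\le d_j}\ \text{ otherwise}.$$
But $\mu$ is balanced, so
$$\langle\nu,P\rangle=-\big(\mu'_\tau(d_\tau)-\mu_\tau(d_\tau)\big)\,|P(d_\tau)|<0 .$$
This contradiction proves uniqueness. ∎

*Proof of Theorem 0.1.* Extend the residue field so that it is infinite, and factor out $\dim M$ general linear combinations of the degree-one generators of $\mathfrak m$. This preserves the graded Betti numbers, the multiplicity, and the hypothesis of (1). We may therefore assume that $M$ has finite length and $c=n=\dim R$.

Apply Theorem 3.1, with $x$ a minimal set of generators of $\mathfrak m$, and then Theorem 4.1. We obtain a unique expansion of $T(F)$, and its sequences satisfy (1) and (2). For $r=0$ this is the required decomposition.

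For $r>0$, uniqueness shows that the expansion is invariant under translation by $r$. Fix a sequence $d^1$ in it. Those $d$ with $d^1\le d<d^1+(r,\dots,r)$ form an $r$-chain, and they represent each orbit once. Summing over one period expresses $\beta(M)$ in terms of their pure tables.

Conversely, take any decomposition of $\beta(M)$ along an $r$-chain. Its translates form an expansion of a periodic table with the same columns as $T(F)$, and with the same sum of $h$ over a period. A periodic function killed by $\nabla^n$ is constant, so this table is $T(F)$. This proves uniqueness.

Finally, uniqueness among real decompositions implies that the pure tables used are linearly independent. Hence the coefficients are rational. ∎

## 5. Frobenius and Real Degree Sequences

The uniqueness in Theorem 0.2 is a numerical fact.

**Lemma 5.1.** *Real numbers $0=d_0<\dots<d_n$ are determined by the numbers $\pi_i(d)$.*

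*Proof.* Put $\rho_i=\sum_{j\ge i}(-1)^{j-i}\pi_j(d)$. Formula (2.1) becomes
$$\sum_{i=1}^n(-1)^{n-i}\rho_i\int_{d_{i-1}}^{d_i}P=P^{(n-1)}\qquad(\deg P<n).$$
The step function with values $(-1)^{n-i}\rho_i$ is thus orthogonal to all polynomials of degree less than $n-1$, so it changes sign $n-1$ times. Since $\rho_n>0$, we get a map $d\mapsto(\rho_1,\dots,\rho_n)$ into $\mathbb R^n_{>0}$.

This map is proper. Taking $P=\prod_{0<j<n}(t-d_j)$ gives $\min_i\rho_i\cdot\int_0^{d_n}|P|\le(n-1)!$. Since $P$ is monic, this bounds $d_n$ when $\rho$ lies in a compact set. The upper bounds on the $\pi_i=\rho_i+\rho_{i+1}$ then keep the gaps away from zero.

It is also a local diffeomorphism. If a tangent vector $\dot d$ lies in the kernel of its derivative, then differentiating (2.1) gives $\sum_{i\ge1}(-1)^i\pi_i\dot d_i\,Q'(d_i)=0$ for all $Q$ of degree at most $n$. This forces $\dot d=0$.

The map is therefore a covering of a convex set by a connected set, and so is a bijection. ∎

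We use the following estimate of Roberts [Ro]; see also [HH, Theorem 6.2].

> If $F$ is a short complex over an $n$-dimensional local ring of characteristic $p$, then $\ell(H_iF^{[q]})=o(q^n)$ for $i>0$. Consequently $q^{-n}\ell(H_0F^{[q]})\to\chi_\infty(F)$.

*Proof of Theorem 0.2 in characteristic $p$.* We may assume that the residue field is infinite. Replacing $I$ by a minimal reduction changes neither $e(I)$ nor the orders. So let $I=(x_1,\dots,x_n)$, and let $I^sH_0F=0$.

The equations of integral dependence give a constant $C$ such that $f^k\in I^{\lfloor a_ik\rfloor-C}$ for every entry $f$ of $\partial_i$ and all large $k$. We also use the elementary inclusion
$$(y_1,\dots,y_n)^{k(m+n-1)}\subseteq(y_1^k,\dots,y_n^k)^m. \tag{5.1}$$

Fix a power $N$ of $p$ with $\lfloor a_iN\rfloor>n$ for all $i$. For large $q$, consider the complex $F^{[Nq]}$ and the parameter ideal $J=(x_1^q,\dots,x_n^q)$. By (5.1), the entries of the $i$-th differential of this complex lie in
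$$I^{q(\lfloor a_iN\rfloor-1)}\subseteq J^{\lfloor a_iN\rfloor-n}.$$
The module $H_0F^{[Nq]}$ is killed by $(x_1^{Nq},\dots,x_n^{Nq})^s$, and hence by $J^{N(s+n-1)}$.

Apply Proposition 3.2 to this pair and let $q\to\infty$. Roberts's estimate, for $F$ and for the Koszul complex on $x$, shows that
$$\varepsilon\to0,\qquad \frac{\ell(H_0F^{[Nq]})}{\ell(R/J)}\to N^n\eta,\qquad\text{where }\eta=\frac{\chi_\infty(F)}{e(I)}.$$
The constants in Proposition 3.2 do not depend on $q$. So the constant table $(\beta_0,\dots,\beta_n;N^n\eta)$ is $(a',b')$-positive, with
$$a'_i=\lfloor a_iN\rfloor-n,\qquad b'=N(s+n-1)+n-1 .$$

Apply Theorem 4.1 with $r=1$, and sum over a period as in the proof of Theorem 0.1. We get a $1$-chain of admissible sequences $d^1,\dots,d^k$ and numbers $\lambda_j>0$ with
$$\sum_j\lambda_j=N^n\eta,\qquad \beta_i=\sum_j\lambda_j\,\pi_i(d^j)=\sum_j\frac{\lambda_j}{N^n}\,\pi_i(d^j/N).$$
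In particular $\eta>0$.

Translate so that $d^1_0=0$. The members of a $1$-chain differ by at most $1$ in each coordinate. Hence, along a subsequence of $N\to\infty$, all the $d^j/N$ converge to a single real sequence $d$. It satisfies $d_i-d_{i-1}\ge a_i$ and $d_n\le s+n-1$. In the limit $\beta_i=\eta\,\pi_i(d)$, and Lemma 5.1 gives uniqueness. ∎

## 6. Characteristic Zero

In general, $\chi_\infty(F)$ is defined as the top local Chern character of $F\otimes\widehat R$, evaluated on the fundamental cycle of $\widehat R$. In characteristic $p$ this agrees with the limit used above [Ro]. We use a description due to Kurano and Roberts [KR], who introduced it for a similar reduction to positive characteristic.

> Let $\psi^2$ be the second Adams operation of Gillet and Soulé [GS]. Then $\chi((\psi^2)^k[F])$ is a polynomial in $2^k$ of degree at most $n$, and the coefficient of $2^{kn}$ is $\chi_\infty(F)$.

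Here $\psi^2[F]=[F\otimes F]-2[\lambda^2F]$, where $\lambda^2$ is the derived exterior square. Interpolating at $k=0,\dots,n$ gives a finite formula
$$\chi_\infty(F)=\sum_j\gamma_j\,\chi(\Phi_jF). \tag{6.1}$$
The $\Phi_j$ are composites of tensor squares and derived exterior squares, so they commute with base change. Both they and the rational numbers $\gamma_j$ depend only on $n$.

*Proof of Theorem 0.2 in characteristic zero.* We may assume that $R$ is complete, that $I=(x_1,\dots,x_n)$, and that $I^sH_0F=0$. We construct data in positive characteristic with the same $n$, $\beta_i$, $a_i$, $s$, $e(I)$ and $\chi_\infty$.

Choose a coefficient field $K$. Then $R$ is finite over $A=K[[X_1,\dots,X_n]]$, where $X_i\mapsto x_i$. As an $A$-algebra, $R$ is generated by elements that are nilpotent modulo $(X)$.

By Popescu's theorem [Po], a regular homomorphism is a filtered colimit of smooth ones. Applied to $\mathbb Q[X]\to A$, this shows that $A$ is a filtered colimit of smooth $\mathbb Z[X]$-algebras. So there is one such algebra $B\to A$ over which the following are defined:

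- a finite $B$-algebra $R_B$ with $R_B\otimes_BA=R$, generated by elements nilpotent modulo $(X)$;
- a finite free $B$-complex $G$ with $H_0G=R_B$, such that $G\otimes_BA$ resolves $R$;
- a free $R_B$-complex $F_B$ descending $F$, with null-homotopies for a power of each $X_i$;
- the equations of integral dependence expressing the orders $a_i$, and the relation $(X)^sH_0F_B=0$.

Let $\mathfrak q\subset B$ be the preimage of the maximal ideal of $A$. The height of an ideal cannot increase under a local homomorphism out of a regular local ring; this is a form of Serre's intersection theorem [Se, Ho]. Apply it to $B_{\mathfrak q}\to A$ and the ideals of minors of $G$. The acyclicity criterion of Buchsbaum and Eisenbud [BE] then shows that $G_{\mathfrak q}$ is acyclic.

After inverting an element outside $\mathfrak q$, we may thus assume that $G$ is acyclic and that $\operatorname{Spec}B/(X)$ is connected. In particular $R_B\otimes_B^{\mathbf L}A=R$.

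Choose a prime $p$ that is a nonzerodivisor on $R_B$ and a nonunit in $B/(X)$; all but finitely many primes will do. Let $A'$ be the localization of $B/pB$ at a prime minimal over $(X)$. It is a regular local ring with regular system of parameters $X$.

Put $R'=R_B\otimes_BA'$ and $F'=F_B\otimes_BA'$. Then $R'=R_B\otimes^{\mathbf L}_BA'$, and $R'$ has the same rank over $A'$ as $R$ has over $A$. Hence $R'$ is local of dimension $n$, its residue field is that of $A'$, and $e((X)R')=e(I)$.

It remains to compare the Dutta multiplicities. The complex $\Phi_jF_B$ is perfect over $B$, with homology supported on $V(X)$. Since $B/(X)$ is regular, its class in the Grothendieck group of such complexes is an integer combination of classes of projective $B/(X)$-modules. Let $m_j$ be the rank of this combination.

The sequence $X$ is a regular system of parameters in both $A$ and $A'$. So derived base change to either ring gives Euler characteristic $m_j$; that is,
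$$\chi(\Phi_jF)=m_j=\chi(\Phi_jF').$$
By (6.1), $\chi_\infty(F)=\chi_\infty(F')$. The theorem for $F$ now follows from the theorem for $F'$, proved in §5. ∎

## References

[BEKS] C. Berkesch, D. Erman, M. Kummini and S. Sam. Shapes of free resolutions over a local ring. Math. Ann. 354 (2012).

[BS1] M. Boij and J. Söderberg. Graded Betti numbers of Cohen–Macaulay modules and the multiplicity conjecture. J. London Math. Soc. 78 (2008).

[BS2] M. Boij and J. Söderberg. Betti numbers of graded modules and the multiplicity conjecture in the non-Cohen–Macaulay case. Algebra Number Theory 6 (2012).

[BE] D. Buchsbaum and D. Eisenbud. What makes a complex exact? J. Algebra 25 (1973).

[EE] D. Eisenbud and D. Erman. Categorified duality in Boij–Söderberg theory and invariants of free complexes. J. Eur. Math. Soc. 19 (2017).

[ES] D. Eisenbud and F.-O. Schreyer. Betti numbers of graded modules and cohomology of vector bundles. J. Amer. Math. Soc. 22 (2009). arXiv:0712.1843.

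[GS] H. Gillet and C. Soulé. Intersection theory using Adams operations. Invent. Math. 90 (1987).

[HK] J. Herzog and M. Kühl. On the Betti numbers of finite pure and linear resolutions. Comm. Algebra 12 (1984).

[HZ] J. Herzog and X. Zheng. Notes on the multiplicity conjecture. Collect. Math. 57 (2006).

[Ho] M. Hochster. *Topics in the Homological Theory of Modules over Commutative Rings.* CBMS Regional Conf. Ser. 24 (1975).

[HH] M. Hochster and C. Huneke. Phantom homology. Mem. Amer. Math. Soc. 490 (1993).

[IMW1] S. Iyengar, L. Ma and M. Walker. Multiplicities and Betti numbers in local algebra via lim Ulrich points. Algebra Number Theory 16 (2022).

[IMW2] S. Iyengar, L. Ma and M. Walker. Lim Ulrich sequences and Boij–Söderberg cones. Forum Math. Sigma 11 (2023).

[KR] K. Kurano and P. Roberts. Adams operations, localized Chern characters, and the positivity of Dutta multiplicity in characteristic 0. Trans. Amer. Math. Soc. 352 (2000).

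[Ma] L. Ma. Lech's conjecture in dimension three. Adv. Math. 322 (2017).

[Po] D. Popescu. General Néron desingularization and approximation. Nagoya Math. J. 104 (1986).

[Ro] P. Roberts. *Multiplicities and Chern Classes in Local Algebra.* Cambridge Tracts in Math. 133 (1998).

[Se] J.-P. Serre. *Local Algebra.* Springer (2000).

[WY] K. Watanabe and K. Yoshida. Hilbert–Kunz multiplicity of three-dimensional local rings. Nagoya Math. J. 177 (2005).
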